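\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frd}{\mathfrak{d}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\sub}{\subseteq}
\newcommand{\Baire}{{}^\kappa\kappa}
\newcommand{\uh}{{\upharpoonright}}
\DeclareMathOperator{\cov}{cover}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\cof}{cofin}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\tr}{tr}

\title{Cicho\'n's diagram at successor cardinals,\\ and its analogy with highness properties of oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}

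\begin{document}
\maketitle

\begin{abstract}
Several nodes of Cicho\'n's diagram merge when it is translated into highness properties of oracles. We determine what happens in the diagram for a successor cardinal $\kappa=2^{<\kappa}$. ZFC proves that $\add(\calM_\kappa)=\frb_\kappa$ and $\cof(\calM_\kappa)=\frd_\kappa$. If $\kappa>\aleph_1$ or $\diamondsuit$ holds, then also $\non(\calM_\kappa)\le\cov(\calM_\kappa)$, so that the diagram is a chain. Conversely, every assignment of regular values that respects this chain can be forced, without large cardinals. In particular $\cov(\calM_\kappa)<\frd_\kappa$ and $\frb_\kappa<\non(\calM_\kappa)$ are consistent, already for $\kappa=\aleph_1$ with CH. This answers a question of Matet and Shelah, and its dual.
\end{abstract}

\section{Introduction}

Cicho\'n's diagram can be drawn in any setting that has functions, eventual domination and meager sets. What changes from one setting to the next is which nodes coincide. We compare two settings:
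\begin{itemize}
\item[(a)] computability theory, where each node is a highness property of Turing oracles;
\item[(b)] the space $\Baire$ for a successor cardinal $\kappa=\mu^+=2^\mu$, where each node is a cardinal between $\kappa^+$ and $2^\kappa$.
\end{itemize}

The first diagram is due to Rupprecht~\cite{Rup} and to Brendle, Brooke-Taylor, Ng and Nies~\cite{BBNN}. Its nodes merge because an oracle that bounds the running time of a computation also knows the result. Thus the meager engulfing oracles are the high ones, which is the analog of $\add(\calM)=\frb$. Likewise an oracle has hyperimmune degree iff it computes a function infinitely often equal to each computable function, iff it computes a weakly 1-generic. This is the analog of $\frd=\frd(\neq^*)=\cov(\calM)$. A question of Kihara recorded in Ref.~\cite{BBNN} asks how much of this survives in higher computability. It has been pursued by replacing the computable sets with larger Turing ideals~\cite{GKT,BGPT}.

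In the second setting one enlarges $\omega$ itself. Bounds are again informative: a bound on an ordinal below $\kappa$ leaves only $\mu$ candidates for it. Hyttinen~\cite{Hy} proved that $\frb_\kappa(\neq^*)=\frb_\kappa$, and Matet and Shelah~\cite{MS} proved that $\frd_\kappa(\neq^*)=\frd_\kappa$. The corresponding problems for meager sets remained. Matet and Shelah asked whether $\cov(\calM_\kappa)<\frd_\kappa$ is consistent for such $\kappa$. For this question and its relatives see the problem list~\cite{KLLS} and the study of the diagram by Brendle, Brooke-Taylor, Friedman and Montoya~\cite{BBFM}. The closest earlier result that we know of is Shelah's model of $\cov(\calM_\kappa)<\frd_\kappa$ for a supercompact $\kappa$~\cite{Sh945}.

In Section~\ref{s:zfc} we prove that
\begin{equation}\label{eq:chain}
\kappa^+\le\add(\calM_\kappa)=\frb_\kappa\le\non(\calM_\kappa)\le\cov(\calM_\kappa)\le\frd_\kappa=\cof(\calM_\kappa)\le2^\kappa .
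\end{equation}
What is new here is the two equalities and the middle inequality. For the middle inequality we assume $\diamondsuit$ if $\kappa=\aleph_1$, and nothing further if $\kappa>\aleph_1$. In Sections~\ref{s:forcing} and~\ref{s:full} we show that any regular values compatible with~\eqref{eq:chain} can be forced over a model of GCH. For $\kappa>\aleph_1$ this describes all the possible regular values of the diagram.

So the equivalence of meager engulfing with highness has a counterpart provable in ZFC, while the counterpart of the equivalence of weak 1-genericity with hyperimmunity is independent.

\section{Cardinal characteristics and Cicho\'n's diagram at $\kappa$}\label{s:defs}

Throughout, $\mu$ is an infinite cardinal and $\kappa=\mu^+=2^\mu$. Hence $\kappa^{<\kappa}=\kappa$. For a relation $R\sub X\times Y$ we use the notation of Ref.~\cite{BBNN}:
\begin{align*}
\frb(R)&=\min\{|F|:F\sub X\land\forall y\in Y\,\exists x\in F\ \neg xRy\},\\
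\frd(R)&=\min\{|G|:G\sub Y\land\forall x\in X\,\exists y\in G\ xRy\}.
\end{align*}
From now on we omit the subscript $\kappa$.

\subsection{Meager sets}

Let $T={}^{<\kappa}\kappa$. We write $|\sigma|$ for the length of $\sigma\in T$. The sets $[\sigma]=\{x\in\Baire:\sigma\sub x\}$ generate the topology of $\Baire$. A set is \emph{meager} if it is a union of $\kappa$ nowhere dense sets. For the ideal $\calM$ of meager sets, put
\[
\add(\calM)=\frb(\sub_\calM),\quad \cof(\calM)=\frd(\sub_\calM),\quad
\non(\calM)=\frb(\in_\calM),\quad \cov(\calM)=\frd(\in_\calM).
\]

A \emph{code} is a function $e\colon T\to T$ such that $e(\sigma)$ properly extends $\sigma$ for every $\sigma$. A point $x$ \emph{meets} $e$ if $e(x\uh\alpha)\sub x$ for unboundedly many $\alpha<\kappa$. Let $X_e$ be the set of points that do not meet $e$. This set is meager.

Conversely, every meager set is contained in some $X_e$. Indeed, a union of fewer than $\kappa$ nowhere dense sets is nowhere dense. So a meager set is an increasing union $\bigcup_{\alpha<\kappa}C_\alpha$ of nowhere dense sets, and we can choose $e$ with $[e(\sigma)]\cap C_{|\sigma|}=\emptyset$.

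\subsection{Combinatorial relations}

For $f,g\in\Baire$, write $f\le^*g$ if $f(\alpha)\le g(\alpha)$ for all sufficiently large $\alpha$, and define $f\neq^*g$ similarly. Let $\frb=\frb(\le^*)$ and $\frd=\frd(\le^*)$. Tracing by slaloms $\kappa\to[\kappa]^{\le\mu}$ yields the same two cardinals, since the subsets of $\kappa$ of size at most $\mu$ are the bounded ones. By the results of Refs.~\cite{Hy,MS} quoted above, so does $\neq^*$.

\subsection{The diagram}

Fig.~\ref{fig:known} shows the standard inequalities, with an arrow for $\le$; see Ref.~\cite{BBFM}. All six cardinals lie between $\kappa^+$ and $2^\kappa$.

\begin{figure}[htbp]
\[
\xymatrix@R=1.5em{
\non(\calM)\ar[r]&\cof(\calM)\\
\frb\ar[u]\ar[r]&\frd\ar[u]\\
\add(\calM)\ar[u]\ar[r]&\cov(\calM)\ar[u]
}
\]
\caption{The standard inequalities at $\kappa$.}\label{fig:known}
\end{figure}

At $\omega$, Bartoszy\'nski and Miller proved $\non(\calM)=\frb(\neq^*)$ and $\cov(\calM)=\frd(\neq^*)$; see Ref.~\cite{BJ}, Section~2.4. These equalities also hold at strongly inaccessible cardinals, by work of Landver and of Blass, Hyttinen and Zhang; see Ref.~\cite{BBFM}. The proofs treat all sequences of a given length at once. At a successor cardinal even the binary sequences of length $\mu$ are too many for this. We therefore have to keep track of the individual initial segments of a point.

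\section{Implications}\label{s:zfc}

\subsection{From bounds to points}

Let $U={}^\mu T$, and fix a bijection $u\mapsto\#u$ from $U$ onto $\kappa$. We identify $\sigma\in T$ with the constant tuple in $U$, so that $\#\sigma$ is defined. A \emph{run} is a sequence $(u_\alpha)_{\alpha<\kappa}$ in $U$ such that each entry of $u_{\alpha+1}$ properly extends the corresponding entry of $u_\alpha$, and entrywise unions are taken at limits. A run produces $\mu$ points of $\Baire$, one for each entry. The ordinals $\#u_\alpha$ are distinct, so they tend to $\kappa$.

The first lemma tries all $\mu$ candidates below a bound, as in Hyttinen's theorem. The point is to let the $\mu$ attempts share one history.

\begin{lemma}\label{lem:run}
To each $f\in\Baire$ we can assign a run $(u^f_\alpha)$ producing points $x^f_i$, $i<\mu$, and to each code $e$ a nondecreasing $g_e\in\Baire$, with the following property. If $g_e(\#u^f_\alpha)\le f(\#u^f_\alpha)$ for unboundedly many $\alpha$, then some $x^f_i$ meets $e$.
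\end{lemma}

\begin{proof}
For $u=(\sigma_i)_{i<\mu}$ let $e(u)=(e(\sigma_i))_{i<\mu}$. Choose a nondecreasing $g_e$ such that $g_e(\#u)\ge\#e(u)$ for all $u$. Fix surjections $\pi_\beta\colon\mu\to\beta+1$ for $\beta<\kappa$.

The run starts with empty entries. Suppose $u^f_\alpha=(\sigma_i)_{i<\mu}$, and let $\beta=f(\#u^f_\alpha)$. Let $\tau_i$ be the $i$-th entry of the tuple numbered $\pi_\beta(i)$. The $i$-th entry of $u^f_{\alpha+1}$ is $\tau_i$ if $\tau_i$ properly extends $\sigma_i$, and is $\sigma_i{}^\frown0$ otherwise.

If $g_e(\#u^f_\alpha)\le\beta$, then $\pi_\beta(i)=\#e(u^f_\alpha)$ for some $i$. For this $i$ we have $e(\sigma_i)\sub x^f_i$, and $|\sigma_i|\ge\alpha$. Since $\kappa$ is regular, a single $i$ occurs for unboundedly many $\alpha$.
\end{proof}

The second lemma is a version of the argument of Miller and Truss for $\add(\calM)=\min(\frb,\cov(\calM))$. Let $\sigma*x$ be the result of replacing $x\uh|\sigma|$ by $\sigma$ in $x$. For $x,f\in\Baire$ define a code $c(x,f)$ by
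\[
c(x,f)(\sigma)=(\sigma*x)\uh\max\{f(\#\sigma),|\sigma|+1\}.
\]

\begin{lemma}\label{lem:copy}
For each code $e$ there is a code $e^*$ with the following property. If $x$ meets $e^*$, then there is $h_{e,x}\in\Baire$ such that for all $f,y\in\Baire$ and $\sigma\in T$,
\[
h_{e,x}(\#\sigma)\le f(\#\sigma)\ \land\ c(x,f)(\sigma)\sub y
\quad\Longrightarrow\quad
\exists\alpha\ge|\sigma|\ \ e(y\uh\alpha)\sub y .
\]
\end{lemma}

\begin{proof}
If $|\sigma|=|\tau|$, then $x\mapsto\sigma*x$ is a homeomorphism from $[\tau]$ onto $[\sigma]$. So the set $\{x:\exists\sigma\ \sigma*x\in X_e\}$ is meager. Let $X_{e^*}$ contain it. If $x$ meets $e^*$, then each $\sigma*x$ meets $e$. Choose $\alpha\ge|\sigma|$ such that $e((\sigma*x)\uh\alpha)\sub\sigma*x$, and let $h_{e,x}(\#\sigma)$ be the length of $e((\sigma*x)\uh\alpha)$.
\end{proof}

\subsection{Dominating and engulfing}

The next result corresponds to the equivalence of high and meager engulfing.

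\begin{theorem}\label{thm:collapse}
$\add(\calM)=\frb$ and $\cof(\calM)=\frd$.
\end{theorem}

\begin{proof}
For $f,f'\in\Baire$ consider the meager set
\[
Y(f,f')=\bigcup_{i<\mu}X_{c(x^f_i,f')}.
\]
Let $e$ be a code, and suppose that $g_{e^*}\le^*f$. By Lemma~\ref{lem:run}, some $x=x^f_i$ meets $e^*$. Suppose also that $h_{e,x}\le^*f'$. By Lemma~\ref{lem:copy}, every point that meets $c(x,f')$ meets $e$. Hence $X_e\sub Y(f,f')$.

Given fewer than $\frb$ codes, we can choose first one $f$ and then one $f'$ that work for all of them. So $\frb\le\add(\calM)$. If $f$ and $f'$ range over a dominating family, then the sets $Y(f,f')$ are cofinal in $\calM$. So $\cof(\calM)\le\frd$.
\end{proof}

Khomskii, Koelbing, Laguzzi and Wohofsky~\cite{KKLW} showed that generalized Laver forcings add $\kappa$-Cohen reals. They asked whether every ${<}\kappa$-closed forcing that adds a dominating function does so. For our $\kappa$ the answer is positive.

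\begin{corollary}
Suppose a forcing adds no sequences of ordinals of length less than $\kappa$, and adds an $f\in\Baire$ that dominates $\Baire\cap V$. Then it adds a $\kappa$-Cohen real over $V$.
\end{corollary}

\begin{proof}
Otherwise, for each $i<\mu$ there is a dense open $D_i\sub T$ in $V$ that contains no initial segment of $x^f_i$. The sequence $(D_i)_{i<\mu}$ is in $V$. So some code $e\in V$ has all its values in $\bigcap_iD_i$. We can take $g_e\in V$, and then Lemma~\ref{lem:run} gives a contradiction.
\end{proof}

\subsection{Uniformity and covering}

Weakly meager engulfing and computing a weakly 1-generic are incomparable properties of oracles~\cite{BBNN}. In contrast, we have the following.

\begin{theorem}\label{thm:linear}
Suppose that $\kappa>\aleph_1$, or that $\kappa=\aleph_1$ and $\diamondsuit$ holds. Then $\non(\calM)\le\cov(\calM)$.
\end{theorem}

\begin{proof}
Shelah~\cite{ShD} proved that $2^\mu=\mu^+$ implies $\diamondsuit_{\mu^+}$ for uncountable $\mu$. So $\diamondsuit_\kappa$ holds in either case.

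\medskip\noindent
\emph{Claim 1. There are a nondecreasing $w\in\Baire$ and a function $\iota\colon\kappa\to\mu$ such that, for all runs $(u_\alpha)$, $(v_\alpha)$ and all $i<\mu$, there are unboundedly many $\delta$ with $\iota(\delta)=i$ and $\#u_\delta,\#v_\delta\in[\delta,w(\delta)]$.}

\smallskip
Use $\diamondsuit_\kappa$ to guess at $\delta$ the triple $((\#u_\alpha)_{\alpha<\delta},(\#v_\alpha)_{\alpha<\delta},i)$. Let $\iota(\delta)$ be the guess for $i$. If $\delta$ is a limit and the guess is correct, then the guess determines $u_\delta$ and $v_\delta$. Choose $w(\delta)$ above their numbers and above the earlier values of $w$. The guess is correct on a stationary set. By Fodor's lemma, the injective functions $\delta\mapsto\#u_\delta$ and $\delta\mapsto\#v_\delta$ are regressive only on nonstationary sets. This proves Claim~1.

\medskip\noindent
\emph{Claim 2. Suppose $H\sub\Baire$ and $|H|<\non(\calM)$. There is $f\in\Baire$ such that, for every $h\in H$, every run $(u_\alpha)$ and every $i<\mu$, there are unboundedly many $\delta$ with $\iota(\delta)=i$ and $h(\#u_\delta)\le f(\#u_\delta)$.}

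\smallskip
We may assume that each $h\in H$ is nondecreasing. The set $\{x^{h\circ w}_j:h\in H,\ j<\mu\}$ has size less than $\non(\calM)$, so it is contained in some $X_e$. Let $f=g_e\circ w$.

Given $h$, let $(v_\alpha)$ be the run assigned to $h\circ w$. None of its points meets $e$. So Lemma~\ref{lem:run} shows that $h(w(\#v_\alpha))<g_e(\#v_\alpha)$ for all large $\alpha$. For all large $\delta$ as in Claim~1 we obtain
\[
h(\#u_\delta)\le h(w(\delta))\le h(w(\#v_\delta))<g_e(\#v_\delta)\le g_e(w(\delta))\le f(\#u_\delta).
\]
This proves Claim~2.

\medskip
Now let $E$ be a set of fewer than $\non(\calM)$ codes. We find a point that meets all of them. Apply Claim~2 to $\{g_{e^*}:e\in E\}$ to obtain $f$, and write $x_i=x^f_i$. By Lemma~\ref{lem:run}, for each $e\in E$ there is $i(e)$ such that $x_{i(e)}$ meets $e^*$. Let $h_e=h_{e,x_{i(e)}}$. Apply Claim~2 again, to $\{h_e:e\in E\}$, to obtain $f'$.

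Define a run of constant tuples by $\sigma_0=\emptyset$ and
\[
\sigma_{\alpha+1}=c(x_{\iota(\alpha)},f')(\sigma_\alpha),
\]
and let $y=\bigcup_\alpha\sigma_\alpha$. For each $e\in E$ there are unboundedly many $\delta$ with $\iota(\delta)=i(e)$ and $h_e(\#\sigma_\delta)\le f'(\#\sigma_\delta)$. By Lemma~\ref{lem:copy}, $y$ meets $e$.
\end{proof}

\section{Making sets meager without dominating}\label{s:forcing}

To increase $\non(\calM)$ we add a function $g\colon T\to\kappa$ such that each of a given collection of points $r$ satisfies $r(\alpha)\neq g(r\uh\alpha)$ for all large $\alpha$. Eventually different forcing would not serve our purpose, since iterating it increases $\frb$ by Hyttinen's theorem. The difference is that $g$ is constrained by $r$ only at initial segments of $r$. We will see that a new $r$ has $\kappa$ possible initial segments of some fixed length, and that a single condition can interfere with only few of them.

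\subsection{The iteration}

We define posets $P_i$ by recursion on $i\le\nu$, for some ordinal $\nu$, and write $P=P_\nu$. Each coordinate $i<\nu$ comes with a type, D or E, and with a list $(\dot r_{ij})_{j<\ell_i}$ of $P_i$-names for elements of $\Baire$.
\begin{itemize}
\item At a coordinate of type D, a \emph{stem} is a partial function from $\kappa$ to $\kappa$ of size less than $\kappa$. A pair $(\alpha,\beta)$ \emph{respects} $r$ if $\beta>r(\alpha)$.
\item At a coordinate of type E, a \emph{stem} is a partial function from $T$ to $\kappa$ of size less than $\kappa$. A pair $(\sigma,\beta)$ \emph{respects} $r$ if $\sigma^\frown\beta\not\sub r$.
\end{itemize}

\begin{definition}
A condition in $P_k$ is a function $p$ with $\dom p\in[k]^{<\kappa}$ and $p(i)=(s^p_i,F^p_i)$, where $s^p_i$ is a stem of the type of $i$ and $F^p_i\in[\ell_i]^{<\kappa}$. We put $q\le p$ if $\dom q\supseteq\dom p$ and, for each $i\in\dom p$,
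\begin{itemize}
\item $s^q_i\supseteq s^p_i$ and $F^q_i\supseteq F^p_i$;
\item for each $j\in F^p_i$, the condition $q\uh i$ forces in $P_i$ that every pair in $s^q_i\setminus s^p_i$ respects $\dot r_{ij}$.
\end{itemize}
\end{definition}

Note that the stems and the sets $F^p_i$ are objects of the ground model. By the \emph{union} of some conditions we mean the coordinatewise union of their stems and of their sets $F_i$. In two cases the union of fewer than $\kappa$ conditions is a common extension:
\begin{itemize}
\item[(U1)] the conditions form a decreasing sequence;
\item[(U2)] any two of them have the same stems at their common coordinates.
\end{itemize}
The first follows by induction on the coordinates. In the second there are no new pairs to check. By (U1), $P$ is ${<}\kappa$-closed. By (U2) and the $\Delta$-system lemma, $P$ is $\kappa^+$-cc.

If $q\le p\uh i$ in $P_i$, then $q\cup p\uh[i,\nu)\le p$. So $P_i$ is a complete suborder of $P$, and an absolute statement about $P_i$-names is forced by $p$ iff it is forced by $p\uh i$.

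Any argument can be added to the domain of a stem $s^p_i$: extend $p\uh i$ to decide the relevant value of each $\dot r_{ij}$ with $j\in F^p_i$, and choose a larger value. So the union $g_i$ of the $i$-th stems in a generic filter $G$ is total.

If $i$ has type D, then $r_{ij}\le^*g_i$ for all $j<\ell_i$. If $i$ has type E, then no $r_{ij}$ meets the code $\sigma\mapsto\sigma^\frown g_i(\sigma)$. We call $i$ a \emph{Cohen coordinate} if it has type D and $\ell_i=0$.

\subsection{Submodels and reductions}

Fix a sufficiently large regular $\chi$. A \emph{closed model} is an $M\prec H(\chi)$ that contains the iteration, with its types and lists, and satisfies ${}^\kappa M\sub M$. Let $M$ be a closed model.

Every antichain of $P\cap M$ has size at most $\kappa$ and hence belongs to $M$. By elementarity, $P\cap M$ is therefore a complete suborder of $P$. A \emph{nice name} for an element of $\Baire$, or for a code, is one given by $\kappa$ maximal antichains deciding its values. The nice $P\cap M$-names are exactly the nice $P$-names in $M$.

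A condition $u\in P\cap M$ is a \emph{reduction} of $p\in P$ if every extension of $u$ in $P\cap M$ is compatible with $p$. The \emph{trace} $\tr(p)$ is the condition with domain $M\cap\dom p$ and values $(s^p_i,F^p_i\cap M)$. Clearly $p\le\tr(p)\in M$. A family of conditions is \emph{balanced} if all its members have the same trace. Taking unions along a decreasing sequence of fewer than $\kappa$ balanced families gives a balanced family.

\begin{lemma}\label{lem:bal}
Let $(p_t)_{t\in I}$ be a family of fewer than $\kappa$ conditions.
\begin{itemize}
\item[(a)] If the family is balanced, then its members have a common reduction.
\item[(b)] Suppose its members have a common reduction, and let $D_t\sub P$ be dense open. Then there is a balanced family of conditions $p'_t\le p_t$ with $p'_t\in D_t$.
\item[(c)] Suppose the family is balanced, $t_0\neq t_1$, and $\dot r$ is a name for an element of $\Baire$ such that $p_{t_0}\Vdash\dot r\notin V[\dot G\cap M]$. Then there is a balanced family of conditions $p'_t\le p_t$ such that $p'_{t_0}$ and $p'_{t_1}$ force incompatible initial segments of $\dot r$.
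\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $v$ be the common trace. Let $A_t$ be an antichain that is maximal among the members of $P\cap M$ incompatible with $p_t$. Then $A_t\in M$.

Well-order $I$. We recursively choose $u_t\in P\cap M$ such that
\begin{itemize}
\item $u_t$ is incompatible with every member of $A_t$;
\item $\dom u_t\supseteq\dom v$, and $u_t$ has the same stems as $v$ on $\dom v$;
\item $\dom u_t\cap\bigcup_{t'<t}\dom u_{t'}\sub\dom v$.
\end{itemize}
The parameters of these requirements are in $M$, and $p_t$ satisfies them. So $u_t$ exists by elementarity. By (U2), the union $u\in M$ of the $u_t$ extends each $u_t$. No extension of $u$ is compatible with a member of $A_t$. By the maximality of $A_t$, the condition $u$ is a reduction of $p_t$.

(b) We first describe one step. Suppose $u$ is a reduction of $p$, and $D$ is dense open. Choose $p'\in D$ below $p$ and $u$. By (a), $p'$ has a reduction. This reduction, $u$ and $\tr(p')$ have a common extension, and so they have one in $M$. Thus $p'$ has a reduction $u'$ with $u'\le u$ and $u'\le\tr(p')$.

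Start with the common reduction and go through $I$ in $\omega$ consecutive rounds. At $t$, apply the step to $D_t$, the current $p_t$ and the current $u$. At limit stages take the union of the previous $u$'s. At any stage each $p_t$ has changed only finitely often, and the current $u$ is a reduction of all the current $p_t$.

Let $p'_t$ be the union of the versions of $p_t$. The trace of each version is extended by a later $u$, and each $u$ is extended by a later version of $p_t$. Hence $\tr(p'_t)$ is the union of all the $u$'s, independently of $t$.

(c) Let $u$ be a common reduction, and let $H\ni u$ be generic for $P\cap M$. The quotient $P/H$ consists of the conditions compatible with all members of $H$. It contains each $p_t$.

Since $p_{t_0}$ forces $\dot r\notin V[H]$, it has two extensions in $P/H$ that decide some $\dot r\uh\alpha$ differently. Choose $q_1\le p_{t_1}$ in $P/H$ deciding $\dot r\uh\alpha$. Let $q_0$ be one of the two extensions that disagrees with $q_1$. Some $u'\le u$ in $H$ forces $q_0$ and $q_1$ into the quotient, and so is a reduction of both. Now apply (b) in $V$, with $q_0,q_1$ in place of $p_{t_0},p_{t_1}$.
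\end{proof}

\subsection{Preservation}

If the model contains all the names used at its own coordinates, the situation is simple.

\begin{lemma}\label{lem:cohen}
Let $M$ be a closed model such that $\ell_i\sub M$ for all $i\in M\cap\nu$. Let $\xi\notin M$ be a Cohen coordinate, and let $\dot e\in M$ be a name for a code. Then $P$ forces that $g_\xi$ meets $\dot e$.
\end{lemma}

\begin{proof}
Let $p\in P$ and $\alpha<\kappa$. We may assume that $s^p_\xi$ is a sequence $\sigma\in T$ of length at least $\alpha$. Choose $q\le\tr(p)$ in $M$ that forces $\dot e(\sigma)=\tau$ for some $\tau$. By hypothesis, $p$ and $\tr(p)$ agree at the coordinates in $M$. So the union of $p$ and $q$ extends both. Extend its stem at $\xi$ to $\tau$.
\end{proof}

The following is the main step of the construction. It puts no restriction on the coordinates of type E. The proof uses a tree of conditions, as in Silver's argument that closed forcing adds no branches to a tree with small levels.

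\begin{theorem}\label{thm:pres}
Let $M$ be a closed model such that $\ell_i\sub M$ for all $i\in M\cap\nu$ of type D. Let $\xi\notin M$ be a Cohen coordinate, and let $\dot h\in M$ be a name for an element of $\Baire$. Then $P$ forces $g_\xi\not\le^*\dot h$.
\end{theorem}

\begin{proof}
Suppose that $p$ forces $g_\xi(\alpha)\le\dot h(\alpha)$ for all $\alpha\ge\delta_0$. We may assume $\xi\in\dom p$.

Call $(i,j)$ an \emph{outside promise} of a condition $q$ if $i\in M\cap\dom q$ and $j\in F^q_i\setminus M$. In this case $i$ has type E. We say that
\begin{itemize}
\item $q$ makes $(i,j)$ \emph{old} if $q\Vdash\dot r_{ij}=\dot r_{ij'}$ for some $j'\in F^q_i\cap M$;
\item $q$ makes $(i,j)$ \emph{new} if $q\Vdash\dot r_{ij}\notin V[\dot G\cap M]$.
\end{itemize}
Any $q$ can be extended to make a given outside promise old or new. For if $q$ does not make it new, then some $q'\le q$ forces $\dot r_{ij}=\dot r$ for a nice name $\dot r\in M$. In $M$ there is a maximal antichain deciding whether $\dot r$ occurs in the $i$-th list, and if so, its least index $j'$ there. This antichain is a subset of $M$. So some extension of $q'$ forces $\dot r_{ij}=\dot r_{ij'}$ for a particular $j'\in M$. Now add $j'$ to $F_i$.

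\medskip
\emph{Construction of a tree of conditions.} Let $\rho\le\mu$ be the least cardinal with $2^\rho=\kappa$. Then $2^{<\rho}<\kappa$. For $\eta\le\rho$ we define balanced families $(p_t)_{t\in{}^\eta2}$, decreasing along branches, and increasing ordinals $\delta_\eta<\kappa$. Let $p_\emptyset=p$. At limits take unions and suprema.

To pass from $\eta$ to $\eta+1$, start with the balanced family given by $p_{t^\frown0}=p_{t^\frown1}=p_t$. Extend it to a balanced family such that the following hold for each $t\in{}^\eta2$ and each outside promise $(i,j)$ of $p_t$.
\begin{enumerate}
\item Each of $p_{t^\frown0}$, $p_{t^\frown1}$ makes $(i,j)$ old or new.
\item Each of $p_{t^\frown0}$, $p_{t^\frown1}$ decides $\dot r_{ij}\uh\delta_\eta$, and has all initial segments of the value in the domain of its $i$-th stem.
\item If $p_t$ makes $(i,j)$ new, then $p_{t^\frown0}$ and $p_{t^\frown1}$ force incompatible initial segments of $\dot r_{ij}$.
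\end{enumerate}
Since $P$ is ${<}\kappa$-closed, (1) and (2) can be achieved by Lemma~\ref{lem:bal}(b). For (3), apply Lemma~\ref{lem:bal}(c) fewer than $\kappa$ times, taking unions at limits. Then choose $\delta_{\eta+1}>\delta_\eta$ above the lengths of the segments in (3), and above the domains of the stems at $\xi$ of all the conditions obtained.

Let $\delta=\delta_\rho$, and let $v$ be the common trace of the conditions $p_b$, $b\in{}^\rho2$. No $p_b$ has $\delta$ in the domain of its stem at $\xi$. Each outside promise $(i,j)$ of $p_b$ is an outside promise of $p_{b\uh\eta}$ for all large $\eta<\rho$. By (2), $p_b$ therefore decides $\dot r_{ij}\uh\delta$, say as $\tau(b,i,j)$, and
\begin{equation}\label{eq:segments}
\text{every proper initial segment of $\tau(b,i,j)$ is in $\dom s^v_i$.}
\end{equation}

\medskip
\emph{Choice of a branch.} Choose $q\le v$ in $M$ that forces $\dot h(\delta)=\beta$ for some $\beta$. Consider the triples $(t,i,j)$ such that $t\in{}^{<\rho}2$ and $(i,j)$ is an outside promise of $p_t$ that $p_t$ makes new. There are fewer than $\kappa$ of them. For each one, (3) shows that $b\mapsto\tau(b,i,j)$ is injective on the branches through $t$. Since $|s^q_i|<\kappa$, fewer than $\kappa$ of these branches satisfy $\tau(b,i,j)\sub\sigma$ for some $\sigma\in\dom s^q_i$. As $2^\rho=\kappa$, we can fix a branch $b$ for which this happens for no triple with $t\sub b$.

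Let $\bar p$ be the union of $q$ and $p_b$, with the pair $(\delta,\beta+1)$ added to the stem at $\xi$. At the coordinates in $M$, the stems of $p_b$ are those of $v$. So $\bar p$ is a condition with the same stems as $q$ on $\dom q$. Hence $\bar p\le q$.

We check that $\bar p\uh k\le p_b\uh k$ by induction on $k$. Outside $M$ the only new pair is at the Cohen coordinate $\xi$, where there is nothing to respect. So let $i\in M\cap\dom p_b$ and $j\in F^{p_b}_i$. We must show that $\bar p\uh i$ forces the pairs in $s^q_i\setminus s^v_i$ to respect $\dot r_{ij}$.

If $j\in M$, then $j\in F^v_i$, and this follows from $q\le v$.

If $j\notin M$ and $p_b$ makes $(i,j)$ old, then $p_b\uh i$ forces $\dot r_{ij}=\dot r_{ij'}$ for some $j'\in F^v_i$. So the previous case applies.

Otherwise, by (1), some $p_t$ with $t\subsetneq b$ makes $(i,j)$ new. Let $\tau=\tau(b,i,j)$, and let $\sigma\in\dom s^q_i\setminus\dom s^v_i$. By~\eqref{eq:segments}, $\sigma$ is not a proper initial segment of $\tau$. By the choice of $b$, we have $\tau\not\sub\sigma$. So $\sigma$ and $\tau$ are incompatible. Since $p_b\uh i$ forces $\tau\sub\dot r_{ij}$, it forces every pair with first entry $\sigma$ to respect $\dot r_{ij}$.

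Thus $\bar p\le p_b\le p$. But $\bar p$ forces $g_\xi(\delta)=\beta+1>\dot h(\delta)$, a contradiction.
\end{proof}

\section{The full diagram}\label{s:full}

\subsection{Prescribing the values}

We first iterate with very long lists, and then intersect the forcing with a suitable elementary submodel. The second step is the method of Goldstern, Kellner, Mej\'ia and Shelah~\cite{GKMS} for Cicho\'n's diagram at $\omega$. We give the details for our situation.

\begin{theorem}\label{thm:main}
Assume GCH, and let $\kappa$ be an infinite successor cardinal. Let
\[
\kappa^+\le\lambda_1\le\lambda_2\le\lambda_3\le\lambda_4\le\lambda_5
\]
be cardinals such that $\lambda_1,\dots,\lambda_4$ are regular and $\cf\lambda_5>\kappa$. Then some ${<}\kappa$-closed $\kappa^+$-cc poset forces $2^{<\kappa}=\kappa$ and
\begin{equation}\label{eq:values}
\begin{gathered}
\add(\calM)=\frb=\lambda_1,\qquad \non(\calM)=\lambda_2,\qquad \cov(\calM)=\lambda_3,\\
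\frd=\cof(\calM)=\lambda_4,\qquad 2^\kappa=\lambda_5 .
\end{gathered}
\end{equation}
\end{theorem}

\begin{proof}
Let $\nu_4=\lambda_5^+$, and let $\nu_{k-1}=\nu_k^+$ for $k=4,3,2,1$.

\medskip
\emph{The iteration.} Build $P$ as in Section~\ref{s:forcing}, of length $\nu_0$, with $\nu_0$ Cohen coordinates. We require $\ell_i\le\nu_4$ at type D and $\ell_i\le\nu_2$ at type E. Since $\nu_0$ is regular and $\nu_0^{\nu_2}=\nu_0$, the usual bookkeeping ensures the following for nice $P$-names for elements of $\Baire$.
\begin{itemize}
\item[(A1)] Any $\nu_4$ such names occur together in the list of a coordinate of type D.
\item[(A2)] Any $\nu_2$ such names occur together in the list of a coordinate of type E.
\end{itemize}
For $\gamma<\nu_0$ let $c_\gamma$ be the generic function at the $\gamma$-th Cohen coordinate. Any nice name belongs to a closed model of size $\nu_4$ that includes $\nu_4$, and to one of size $\nu_2$ that includes $\nu_2$. Applying Theorem~\ref{thm:pres} to the first kind of model, and Lemma~\ref{lem:cohen} to the second, we obtain:
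\begin{itemize}
\item[(B1)] For each nice name $\dot h$ for an element of $\Baire$ there is a set $Z$ of size at most $\nu_4$ such that $P$ forces $c_\gamma\not\le^*\dot h$ for all $\gamma\in\nu_0\setminus Z$.
\item[(B2)] For each nice name $\dot e$ for a code there is a set $Z$ of size at most $\nu_2$ such that $P$ forces $c_\gamma\notin X_{\dot e}$ for all $\gamma\in\nu_0\setminus Z$.
\end{itemize}

\medskip
\emph{The submodel.} Expand $H(\chi)$ by a well-order, so that intersections of elementary submodels are elementary. Put
\[
(\zeta_1,\zeta_2,\zeta_3,\zeta_4)=(\lambda_3,\lambda_2,\lambda_4,\lambda_1).
\]
For $k=1,2,3,4$ in turn, choose an increasing chain $(N^k_\alpha)_{\alpha<\zeta_k}$ of closed models, not required to be continuous, such that
\begin{itemize}
\item $N^k_\alpha$ has size $\nu_k$, includes $\nu_k+1$, and is closed under sequences of length less than $\nu_k$;
\item $N^k_\alpha$ contains as elements the previously chosen chains and each $N^k_\beta$ with $\beta<\alpha$.
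\end{itemize}
Let $N^k=\bigcup_\alpha N^k_\alpha$. Finally, let $N^5$ be a closed model of size $\lambda_5$ that includes $\lambda_5$ and contains the four chains. All this is possible by GCH.

Then $N=N^1\cap\dots\cap N^5$ is a closed model of size $\lambda_5$ that includes $\lambda_5$. We force with $P\cap N$. This is a ${<}\kappa$-closed, $\kappa^+$-cc complete suborder of $P$. So it preserves cofinalities and $2^{<\kappa}=\kappa$. We need two facts about $N$.

First,
\begin{equation}\label{eq:inter}
N^1_{\alpha_1}\cap\dots\cap N^m_{\alpha_m}\in N
\qquad\text{for all $1\le m\le4$ and $\alpha_k<\zeta_k$.}
\end{equation}
For $k<m$, this set belongs to $N^k$ because it is a subset of $N^k_{\alpha_k}$ of size less than $\nu_k$. For $k\ge m$, it belongs to $N^k$ because each of the models being intersected does.

Second, for $1\le k\le4$ the set $\gamma(k,\alpha)=N^k_\alpha\cap\nu_{k-1}$ is an ordinal below $\nu_{k-1}$. It belongs to $N^l$ for $l<k$ because $\nu_{k-1}\sub N^l$, and for $l\ge k$ because $N^k_\alpha\in N^l$. So $\gamma(k,\alpha)\in N$. Moreover,
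\begin{equation}\label{eq:escape}
\text{if $Z\in N$ and $|Z|\le\nu_k$, then $\gamma(k,\alpha)\notin Z$ for all large $\alpha<\zeta_k$.}
\end{equation}
Indeed, for large $\alpha$ we have $Z\in N^k_\alpha$ and hence $Z\sub N^k_\alpha$, while $\gamma(k,\alpha)\notin N^k_\alpha$.

\medskip
\emph{The values.} Let $G$ be $P$-generic, and work in $V[G\cap N]$. Every element of $\Baire$ and every code has a nice name in $N$. The $c_\gamma$ with $\gamma<\lambda_5$ are distinct and belong to this model. So $2^\kappa=\lambda_5$.

By~\eqref{eq:inter}, (A1) and elementarity, for each quadruple $(\alpha_1,\dots,\alpha_4)$ there is a coordinate in $N$ whose generic function dominates all functions with a nice name in $N^1_{\alpha_1}\cap\dots\cap N^4_{\alpha_4}$. Any fewer than $\lambda_1$ elements of $N$ lie in one such intersection, and there are $\lambda_4$ quadruples. So $\frb\ge\lambda_1$ and $\frd\le\lambda_4$.

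Likewise, by (A2), for each pair $(\alpha_1,\alpha_2)$ there is a coordinate in $N$ that adds a meager set containing all points with a nice name in $N^1_{\alpha_1}\cap N^2_{\alpha_2}$. Any fewer than $\lambda_2$ elements of $N$ lie in one such intersection, and there are $\lambda_3$ pairs. So $\non(\calM)\ge\lambda_2$ and $\cov(\calM)\le\lambda_3$.

For names in $N$, the sets $Z$ in (B1) and (B2) can be taken in $N$. Let $k\in\{3,4\}$. By (B1) and~\eqref{eq:escape}, each function dominates $c_{\gamma(k,\alpha)}$ for only boundedly many $\alpha<\zeta_k$. As $\zeta_k$ is regular, this gives $\frb\le\zeta_k\le\frd$. So $\frb\le\lambda_1$ and $\frd\ge\lambda_4$.

Now let $k\in\{1,2\}$. By (B2) and~\eqref{eq:escape}, each meager set contains $c_{\gamma(k,\alpha)}$ for only boundedly many $\alpha<\zeta_k$. This gives $\non(\calM)\le\zeta_k\le\cov(\calM)$. So $\non(\calM)\le\lambda_2$ and $\cov(\calM)\ge\lambda_3$.

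The values of $\add(\calM)$ and $\cof(\calM)$ follow from Theorem~\ref{thm:collapse}.
\end{proof}

\begin{corollary}
Assume GCH. Let $\kappa>\aleph_1$ be a successor cardinal, let $\lambda_1,\dots,\lambda_4$ be regular cardinals, and let $\lambda_5$ be a cardinal. The following are equivalent.
\begin{itemize}
\item[(i)] $\kappa^+\le\lambda_1\le\lambda_2\le\lambda_3\le\lambda_4\le\lambda_5$ and $\cf\lambda_5>\kappa$.
\item[(ii)] Some cofinality preserving forcing extension satisfies $2^{<\kappa}=\kappa$ and~\eqref{eq:values}.
\end{itemize}
\end{corollary}

\begin{proof}
(i) $\Rightarrow$ (ii): Theorem~\ref{thm:main}.

(ii) $\Rightarrow$ (i): Apply Fig.~\ref{fig:known}, Theorem~\ref{thm:linear} and K\"onig's theorem in the extension.
\end{proof}

\subsection{Allowed cuts of the diagram}

Suppose that each node of Fig.~\ref{fig:known} is assigned $\kappa^+$ or $\kappa^{++}$, and that both values occur. By Theorem~\ref{thm:collapse} we must have $\add(\calM)=\frb=\kappa^+$ and $\frd=\cof(\calM)=\kappa^{++}$. Four cases are left.

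\begin{enumerate}
\item \emph{$\non(\calM)=\kappa^+$ and $\cov(\calM)=\kappa^{++}$.} This is the familiar result of adding $\kappa^{++}$ Cohen subsets of $\kappa$ to a model of GCH.
\item \emph{$\non(\calM)=\cov(\calM)=\kappa^{++}$.} This is consistent by Theorem~\ref{thm:main}. Here $\frb(\neq^*)<\non(\calM)$. For oracles the two corresponding properties coincide: both say ``high or DNR''.
\item \emph{$\non(\calM)=\cov(\calM)=\kappa^+$.} This is consistent by Theorem~\ref{thm:main}, which answers the question of Matet and Shelah. Here $\cov(\calM)<\frd(\neq^*)$. For oracles both of the corresponding properties say ``of hyperimmune degree''.
\item \emph{$\non(\calM)=\kappa^{++}$ and $\cov(\calM)=\kappa^+$.} By Theorem~\ref{thm:linear} this is impossible, unless perhaps $\kappa=\aleph_1$ and $\diamondsuit$ fails.
\end{enumerate}

In particular, neither of the Bartoszy\'nski--Miller characterizations is provable at a successor cardinal $\kappa=2^{<\kappa}$.

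\begin{question}
Let $\kappa=\aleph_1$. Does CH alone imply $\non(\calM)\le\cov(\calM)$?
\end{question}

\section{Final comments}

The two halves of the paper use the hypothesis on $\kappa$ differently. Section~\ref{s:zfc} needs a single cardinal $\mu<\kappa$ that maps onto every nonzero ordinal below $\kappa$. Section~\ref{s:forcing} needs only that $\kappa^{<\kappa}=\kappa$ and that $2^\rho=\kappa$ for some $\rho<\kappa$. So suppose that $\kappa=\kappa^{<\kappa}$ is weakly but not strongly inaccessible, and that GCH holds from $\kappa$ on. The proof of Theorem~\ref{thm:main} then still gives the stated values of $\frb$, $\non(\calM)$, $\cov(\calM)$, $\frd$ and $2^\kappa$. We do not know whether Theorems~\ref{thm:collapse} and~\ref{thm:linear} extend to such $\kappa$.

We have prescribed only regular values for $\non(\calM)$, $\cov(\calM)$ and $\frd$. Which singular values they can take simultaneously remains to be determined.

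\end{document}
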